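\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\RCD}{\mathrm{RCD}^*}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathsf K}
\newcommand{\eps}{\varepsilon}

\title{Topological upper bounds for the Laplace and volume spectra\\ of compact K\"ahler manifolds}
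\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We bound every Laplace eigenvalue of a non-uniruled compact K\"ahler manifold by its volume and its total scalar curvature, with constants depending only on the dimension. For an arbitrary compact K\"ahler manifold one further symplectic invariant, the Gromov width, suffices. This extends the genus bounds of Yang--Yau and Korevaar to all dimensions and answers a question of Polterovich. The same quantities bound the min--max widths.
\end{abstract}

\section{Introduction}

On a closed orientable surface, area and topology control the whole Laplace spectrum. For the first eigenvalue this is due to Hersch \cite{He} and Yang--Yau \cite{YY}, and for all eigenvalues to Korevaar \cite{Kor}. In the form given by Hassannezhad \cite{Ha}, the estimate on a surface $\Sigma$ of genus $\gamma$ is $\lambda_k\Area(\Sigma)\le C(\gamma+k)$. For $\gamma\geq1$ the Gauss--Bonnet formula turns it into
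\begin{equation}\label{eq:surface}
\lambda_k\le C\Big(-\bar S+\frac{k}{\Area(\Sigma)}\Big),
\end{equation}
where $\bar S$ is the average scalar curvature. No curvature bound is assumed, and the conformal structure does not appear.

Nothing of this kind holds for general metrics in higher dimensions. The first eigenvalue is unbounded among Riemannian metrics of fixed volume \cite{CD}, and even among metrics compatible with a fixed symplectic form \cite{Po,Bu}. For K\"ahler metrics there are positive results once the complex structure is fixed. Bourguignon, Li and Yau \cite{BLY} bounded $\lambda_1$ in each K\"ahler class of a projective manifold. In response to a question of Yau \cite{Y96}, Kokarev \cite{Kok} proved $\lambda_k\le Ck$ in the presence of a nonconstant holomorphic map to projective space. Recently Yuan \cite{Yu} removed that hypothesis, and obtained the Weyl order $\lambda_k\le Ck^{1/n}$ on projective manifolds of complex dimension $n$. In all these theorems the constant depends on the complex structure, through a holomorphic map or a reference metric. They are therefore analogues of bounds in a fixed conformal class, and they leave open whether the topological inequality \eqref{eq:surface} has an analogue.

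Polterovich \cite{Po} took the first step in that direction. He fixed a symplectic form $\omega$, let the compatible complex structure vary, and showed that
\[
\lambda_1\le C(n)\Big(n+2-\frac{c_1(M)\cdot[\omega]^{n-1}}{[\omega]^n}\Big)
\]
when $[\omega]$ is integral. The proof uses an effective projective embedding, and for rational classes the resulting bound grows with the denominator. He asked what happens for irrational classes, noting that even the case of the four-torus was unclear \cite[Remark 1.2.C]{Po}.

In this paper we prove the analogue of \eqref{eq:surface} in every dimension, with no assumption of rationality or projectivity. In particular we answer Polterovich's question, for all eigenvalues at once.

\medskip

Let $(M,J,\omega)$ be a connected compact K\"ahler manifold of complex dimension $n\ge1$, and let $\alpha=[\omega]$. Its volume and its average Riemannian scalar curvature are
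\[
V=\frac{\alpha^n}{n!},\qquad \bar S=4\pi n\,\frac{c_1(M)\cdot\alpha^{n-1}}{\alpha^n}.
\]
Its Gromov width $c_G>0$ is the supremum of $\pi r^2$ over the standard balls $B^{2n}(r)$ that embed symplectically in $(M,\omega)$. None of these three numbers depends on $J$. We write $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues of the Laplace--Beltrami operator. The manifold is \emph{uniruled} if it is covered by rational curves; among curves, only the sphere is uniruled.

\begin{theorem}\label{thm:main}
Suppose that $M$ is not uniruled. Then for every $\eps>0$ and every $k\ge1$,
\[
\lambda_k\le\Big(\frac14+\eps\Big)(-\bar S)+C(n,\eps)\Big(\frac kV\Big)^{\frac1n}.
\]
\end{theorem}

\begin{theorem}\label{thm:general}
For every connected compact K\"ahler manifold, every $\eps>0$ and every $k\geq1$,
\[
\lambda_k\le\Big(\frac14+\eps\Big)\Big(\frac{8\pi n^2}{c_G}-\bar S\Big)+C(n,\eps)\Big(\frac kV\Big)^{\frac1n}.
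\]
\end{theorem}

The last term has the order dictated by Weyl's law. The number $\frac14$ is the smallest coefficient that works in all dimensions, and Theorem~\ref{thm:main} is false for uniruled manifolds; see Remark~\ref{rem:sharp}. Theorem~\ref{thm:general} settles Polterovich's question:

\begin{corollary}
For every connected closed symplectic manifold $(M^{2n},\omega)$ there is a constant $C(M,\omega)$ such that $\lambda_k\le C(M,\omega)\,k^{\frac1n}$ for all $k\ge1$ and all complex structures compatible with $\omega$.
\end{corollary}

The method also applies to the volume spectrum $W_1\le W_2\le\cdots$, the sequence of min--max values of the area of hypersurfaces. Its definition is recalled in Section~\ref{sec:width}.

\begin{theorem}\label{thm:width}
Let $\sigma=-\bar S$ if $M$ is not uniruled, and $\sigma=8\pi n^2/c_G-\bar S$ otherwise. Then for every $k\ge1$,
\[
W_k\le C(n)\Big(\sqrt\sigma\,V+V^{1-\frac1{2n}}k^{\frac1{2n}}\Big).
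\]
\end{theorem}

For $n\geq2$, min--max theory \cite{Pi,SS} then produces a closed minimal hypersurface, smooth off a set of codimension at least seven, of area at most $C(n)(\sqrt\sigma\,V+V^{1-1/2n})$. For $n=1$, Theorem~\ref{thm:width} is due to Balacheff--Sabourau \cite{BS} and Liokumovich \cite{Li}. Bounds within a conformal class were proved in \cite{GL,Wa}.

All three theorems rest on Proposition~\ref{prop:spread}. Given a measure on $M$, it provides an auxiliary K\"ahler metric with Ricci curvature at least $-1$ in which every unit ball has small measure. This takes the place of the balanced projective embedding in \cite{He,BLY}. To keep the constants independent of $J$, the auxiliary metric has to be built on a minimal model, and it is singular in general. Here we rely on the recent preprints of Hacon--Xie \cite{HX} and Ou \cite{Ou}. When $K_M$ is nef they are not needed, and all the metrics below are smooth.

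\section{Preparations in K\"ahler geometry}

Unless other dependence is indicated, $C$ and $c$ denote positive constants depending only on $n$. A K\"ahler form $\eta$ has Riemannian metric $g_\eta$, volume form $\dd V_\eta=\eta^n/n!$, and Laplacian $\Delta_\eta=2\tr_\eta\ddb$. Put $\K_M=2\pi c_1(K_M)$ and
\[
\tau=\min\{t\ge0:\ \K_M+t\alpha\text{ is pseudoeffective}\},\qquad
\kappa=2n\,\frac{(\K_M+\tau\alpha)\cdot\alpha^{n-1}}{\alpha^n}=2n\tau-\bar S\ \ge0 .
\]
We will prove the estimates in terms of $\kappa$. The following statement is the case of \cite[Theorems 1.1 and 1.5]{HX} in which the variety is smooth and the boundary is a K\"ahler class.

\begin{theorem}[Hacon--Xie]\label{thm:HX}
Let $\beta$ be a K\"ahler class on $M$. There is a bimeromorphic map $M\dashrightarrow M'$, whose inverse contracts no divisor, to a normal compact K\"ahler space with $K_{M'}$ $\mathbb Q$-Cartier, with the following properties. Let $\beta'$ be the transform of $\beta$, and let $\Phi:Y\to M$, $\Phi':Y\to M'$ be a common resolution with $Y$ K\"ahler.
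\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $c_1(K_M)+\beta$ is pseudoeffective, then $c_1(K_{M'})+\beta'$ is the pullback of a K\"ahler class by a holomorphic map, and $\Phi^*(c_1(K_M)+\beta)-\Phi'^*(c_1(K_{M'})+\beta')$ is the class of an effective $\Phi'$-exceptional $\R$-divisor.
\item Otherwise $M'$ is a Mori fibre space: there is a contraction $M'\to Z$ of a $(c_1(K_{M'})+\beta')$-negative extremal ray with $\dim Z<n$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:kappa}
If $M$ is not uniruled, then $\kappa=-\bar S$. In all cases $\kappa\le 8\pi n^2/c_G-\bar S$.
\end{lemma}

\begin{proof}
The canonical class of a non-uniruled compact K\"ahler manifold is pseudoeffective, by \cite{Ou} (and \cite{BDPP} in the projective case). So $\tau=0$ in that case. It remains to prove $\tau\le4\pi n/c_G$; compare \cite{BCF,Ts} for projective manifolds.

Let $0<t<\tau$ and apply Theorem~\ref{thm:HX}(b) to $\beta=t\alpha/2\pi$. By the negativity lemma, $\Phi'^*\beta'-\Phi^*\beta$ is the class of an effective exceptional divisor. Hence a curve $\Gamma'$ through a general point of $M'$ and its transform $\Gamma\subset M$ satisfy $0<\beta\cdot\Gamma\le\beta'\cdot\Gamma'$. In particular $\beta'$ is positive on the contracted ray, so $-K_{M'}$ is ample on the general fibre. By \cite{MM}, a general point of such a fibre lies on a rational curve $\Gamma'$ in the fibre with $-K_{M'}\cdot\Gamma'\le2n$. Then $\beta\cdot\Gamma\le\beta'\cdot\Gamma'<2n$. Thus a general point of $M$ lies on a rational curve of area less than $4\pi n/t$.

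By the theorem of Koll\'ar \cite{Kol} and Ruan \cite{Ru} (see \cite{St} for the K\"ahler setting), the class of a rational curve of least area through a very general point has a nonzero genus zero Gromov--Witten invariant with a point insertion. By Gromov's non-squeezing argument \cite{Gr}, its area is at least $c_G$. Therefore $c_G\le4\pi n/t$, and we let $t\to\tau$.
\end{proof}

For the rest of this section and the next, fix a number $q>0$.

\begin{lemma}\label{lem:model}
There are a compact K\"ahler manifold $(Y,\omega_Y)$, a modification $\Phi:Y\to M$, a smooth closed form $\chi\ge0$ on $Y$, and a divisor $E=\sum a_iE_i$ with real $a_i>0$ whose support contains the exceptional set of $\Phi$, such that
\[
\K_Y+(\tau+2q)\Phi^*\alpha=[\chi]+2\pi[E],\qquad [\chi]^{n-1}\cdot E_i=0\ \text{ for all }i,\qquad [\chi]-q\Phi^*\alpha\ \text{ is big}.
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:HX}(a) to $\beta=(\tau+2q)\alpha/2\pi$. Let $\chi=\Phi'^*\chi'$, where $\chi'\geq0$ is a smooth form in $2\pi(c_1(K_{M'})+\beta')$. Let $E$ be the sum of the divisor in (a) and the Jacobian divisor of $\Phi$. Then $E$ is $\Phi'$-exceptional, and the first two identities follow.

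The class $\K_Y+(\tau+q)\Phi^*\alpha$ is big, so it contains a K\"ahler current $\mathcal T$. Write $\mathcal T+q\Phi^*\omega=\chi+2\pi[E]+\ddb v$, where $[E]$ now denotes the current of integration. The function $v$ descends to a $\chi'$-plurisubharmonic function off a subset of codimension at least two in $M'$, and this extends to $M'$ by normality. Hence $\mathcal T+q\Phi^*\omega\ge2\pi[E]$. Since $\Phi^*\omega$ is smooth, Siu's decomposition shows that $\mathcal T-2\pi[E]$ is still a K\"ahler current. Its class is $[\chi]-q\Phi^*\alpha$.
\end{proof}

From now on we omit $\Phi^*$. Let $s_i$ be the canonical section of $\mathcal O(E_i)$, fix Hermitian metrics with curvature forms $\Theta_i\in2\pi[E_i]$, and put $|s|^2=\prod|s_i|^{2a_i}$. By Lemma~\ref{lem:model} there is a smooth volume form $\Upsilon$ on $Y$ with
\[
\Ric(\Upsilon)+\sum a_i\Theta_i=-\chi+(\tau+2q)\omega .
\]
By \cite{De}, the class $[\chi]-q\alpha$ contains a K\"ahler current with analytic singularities. Add to its potential a small multiple of $\log|s|^2$, and subtract a large constant. We obtain a function $\psi$ which is smooth on a Zariski open set $\Omega\subset Y\setminus\operatorname{Supp}E$, tends to $-\infty$ along $Y\setminus\Omega$, and satisfies
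\begin{equation}\label{eq:psi}
\eta_0:=\chi-q\omega+\ddb\psi>0,\qquad \eta_0^n\ge e^\psi|s|^2\Upsilon\qquad\text{on }\Omega .
\end{equation}
We regard $\Omega$ also as a Zariski open subset of $M$, and let $\nu$ be the finite measure $e^\psi|s|^2\Upsilon/n!$ on $\Omega$.

Let $\mathcal H$ be the set of $\phi\in C^\infty(M)$ with $\theta_\phi=q\omega+\ddb\phi>0$. For $\phi\in\mathcal H$ consider the equation
\begin{equation}\label{eq:MA}
\eta^n=e^{u-\phi}|s|^2\Upsilon,\qquad \eta=\chi+\ddb u .
\end{equation}
For $0<\delta\le1$, the Aubin--Yau theorem \cite{Y78} gives smooth K\"ahler metrics on $Y$ solving
\[
\eta_\delta^n=e^{u_\delta-\phi}\prod(|s_i|^2+\delta)^{a_i}\,\Upsilon,\qquad \eta_\delta=\chi+\delta\omega_Y+\ddb u_\delta .
\]
We use the standard theory of such equations in a semipositive and big class \cite{EGZ,Pa,BBEGZ}. The $u_\delta$ are bounded on $Y$, and bounded with all derivatives on compact subsets of $\Omega$, uniformly in $\delta$ and for $\phi$ in bounded subsets of $C^\infty(M)$. As $\delta\to0$ they converge in $C^\infty_{\rm loc}(\Omega)$ to the unique bounded $\chi$-plurisubharmonic solution $u$ of \eqref{eq:MA}. By the maximum principle for $u_\delta$, the map $\phi\mapsto u$ is $1$-Lipschitz for the supremum norm. It is therefore continuous from $C^\infty(M)$ to $C^\infty_{\rm loc}(\Omega)$.

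Thus $\eta=\eta_\phi$ is a K\"ahler metric on $\Omega$, and
\begin{equation}\label{eq:ric}
\Ric(\eta)=-\eta+(\tau+q)\omega+\theta_\phi\ \ge\ -\eta+\theta_\phi .
\end{equation}
Write $m=\dd V_\eta$. Its mass $m(\Omega)=[\chi]^n/n!$ does not depend on $\phi$. The function $T=\tr_{g_\omega}g_\eta=2\tr_\omega\eta$ satisfies $|\dd f|^2_{\omega}\le T|\dd f|_\eta^2$ for every $f$, and by Lemma~\ref{lem:model},
\begin{equation}\label{eq:trace}
\int_\Omega T\,\dd V_\omega\le\frac{2[\chi]\cdot\alpha^{n-1}}{(n-1)!}\le(\kappa+4nq)V .
\end{equation}
Until the end of Section~\ref{sec:spread}, the symbols $\nabla$, $\Delta$ and $W^{1,2}$ refer to $(\Omega,\eta)$ unless stated otherwise.

\begin{lemma}\label{lem:w}
The function $w=u-\phi-\psi$ has compact sublevel sets in $\Omega$, and
\[
m=e^w\nu,\qquad w\ge0,\qquad\Delta w\le2n,\qquad\int_\Omega|\nabla\log(1+w)|^2\,\dd m\le 8n\,m(\Omega).
\]
Moreover $C_c^\infty(\Omega)$ is dense in $W^{1,2}$.
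\end{lemma}

\begin{proof}
The sublevel sets are compact because $u$ is bounded, and $m=e^w\nu$ is \eqref{eq:MA}. We have $\eta-\ddb w=\theta_\phi+\eta_0>0$, so $\Delta w\le2n$. At a minimum point of $w$ this also gives $\eta\ge\eta_0$, and then $w\geq0$ by \eqref{eq:psi}. For $R>0$,
\[
\int_{\{w<R\}}|\nabla w|^2\,\dd m=\int(R-w)_+\Delta w\,\dd m\le2nR\,m(\Omega).
\]
Summing over the sets $\{2^j\le1+w<2^{j+1}\}$ gives the integral bound. The compactly supported functions $(1-w/R)_+$ tend to $1$ and their energies tend to $0$. Multiplying bounded elements of $W^{1,2}$ by them proves the density.
\end{proof}

Let $(X,d)$ be the metric completion of $(\Omega,g_\eta)$, with $m$ extended by zero. The next lemma is a variant of a theorem of Guo--Song--Sturm \cite{GSS}, from whom we take the use of a logarithmic gradient estimate. Their statement assumes smoothness on the whole regular locus of the model, so we include a proof for our metrics.

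\begin{lemma}\label{lem:rcd}
$(X,d,m)$ is an $\RCD(-1,2n)$ space.
\end{lemma}

\begin{proof}
By the density in Lemma~\ref{lem:w}, the Cheeger energy of $X$ is the Dirichlet form of $(\Omega,\eta)$ with domain $W^{1,2}$. Since $d$ is the length distance of $\Omega$, every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative. By \cite[Theorem 7]{EKS} (compare \cite{Ho}), it is then enough to prove
\begin{equation}\label{eq:BE}
\frac12\int|\nabla f|^2\Delta\varphi\,\dd m\ge\int\varphi\Big(\frac{(\Delta f)^2}{2n}+\langle\nabla f,\nabla\Delta f\rangle-|\nabla f|^2\Big)\dd m
\end{equation}
for $f,\varphi$ in the domain of $\Delta$ with $\Delta f\in W^{1,2}$, $\varphi\ge0$ and $\varphi,\Delta\varphi\in L^\infty$. Approximating $(2-\Delta)f$ in $W^{1,2}$, we may assume that $f=(2-\Delta)^{-1}\zeta$ with $\zeta\in C_c^\infty(\Omega)$.

\emph{Step 1: the Ricci curvature of $\eta_\delta$.} We have $\Theta_i+\ddb\log(|s_i|^2+\delta)\ge\frac{\delta}{|s_i|^2+\delta}\Theta_i$. So for a large constant $C'$ independent of $\delta$, the form
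\[
\Xi_\delta=\sum a_i\Big(\Theta_i+\ddb\log(|s_i|^2+\delta)+\frac{C'\delta}{|s_i|^2+\delta}\,\omega_Y\Big)
\]
is semipositive. The equation for $\eta_\delta$ gives $\Ric(\eta_\delta)\ge-\eta_\delta-\Xi_\delta\geq-(1+b_\delta)\eta_\delta$, where $b_\delta=\tr_{\eta_\delta}\Xi_\delta$. We claim that $\int_Yb_\delta\,\eta_\delta^n=n\int_Y\Xi_\delta\wedge\eta_\delta^{n-1}\to0$. The closed part of $\Xi_\delta$ contributes a multiple of $E\cdot[\chi+\delta\omega_Y]^{n-1}$, which tends to $0$ by Lemma~\ref{lem:model}. The measures $\omega_Y\wedge\eta_\delta^{n-1}$ converge pointwise on $\Omega$ to $\omega_Y\wedge\eta^{n-1}$. No mass is lost, because $u$ is bounded, so they converge in $L^1$. Hence the remaining terms also tend to $0$.

\emph{Step 2: $\nabla^2f\in L^2$.} In this step we compute with $\eta_\delta$. Solve $(2-\Delta)f_\delta=\zeta$ on $Y$. The functions $f_\delta$ and $\Delta f_\delta$ are uniformly bounded and have uniformly bounded energies. A subsequence converges locally smoothly on $\Omega$ to a solution in $W^{1,2}$, which must be $f$.

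Split the Hessian $H$ of $f_\delta$ into its $J$-invariant part $H^+$ and its anti-invariant part $H^-$. The K\"ahler identities give $\int|H^+|^2=\frac12\int(\Delta f_\delta)^2$. For a unit vector $\xi$ we have $|H^\pm\xi|=|H^\pm J\xi|$, so $2|H^\pm\xi|^2\le|H^\pm|^2$. Hence $v=|\nabla f_\delta|^2$ satisfies $|\nabla v|^2\le2v(|H^+|+|H^-|)^2$. Fix $A>0$ and put $a=A/(A+v)$, so that $av\le\min(v,A)$. Bochner's formula gives
\begin{align*}
\tfrac12\Delta\big(A\log(A+v)\big)
&\ge a|H|^2-a(1-a)(|H^+|+|H^-|)^2-|\nabla f_\delta||\nabla\Delta f_\delta|-v-Ab_\delta\\
&\ge\tfrac12a^2|H|^2-2|H^+|^2-|\nabla f_\delta||\nabla\Delta f_\delta|-v-Ab_\delta .
\end{align*}
Integrate over $Y$ and let $\delta\to0$. By Step 1 we obtain a bound for $\int_\Omega a^2|\nabla^2f|^2\dd m$ that does not depend on $A$. Now let $A\to\infty$.

\emph{Step 3.} By Step 2, $|\nabla f|\in W^{1,2}$. On $\Omega$, the inequalities of Bochner and Kato give $\Delta|\nabla f|\ge|\nabla f|-|\nabla\zeta|$ weakly. Testing with $(|\nabla f|-\max|\nabla\zeta|)_+$, as Lemma~\ref{lem:w} allows, shows that $|\nabla f|$ is bounded. Hence $|\nabla f|^2\in W^{1,2}$. The pointwise Bochner inequality on $\Omega$ can therefore be tested with any nonnegative $\varphi\in W^{1,2}$, and \eqref{eq:BE} follows.
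\end{proof}

\section{Spreading a measure by an auxiliary metric}\label{sec:spread}

Balls $B(x,r)$ are taken in $(X,d)$. We recall four properties of $\RCD(-1,2n)$ spaces, all classical when $X$ is smooth.

\begin{enumerate}[label=(R\arabic*)]
\item The space $X$ is proper and geodesic, and the Bishop--Gromov inequality holds \cite{EKS}. In particular $m(B(x,R))\le C(n,R)\,m(B(x,\frac12))$, and a $1$-separated subset of a ball of radius $R$ has at most $C(n,R)$ points.
\item Almost every pair $(y,z)$ is joined by a unique minimizing geodesic $\gamma_{yz}:[0,1]\to X$, and the measure contraction property holds \cite{GRS}. So if $y,z$ are independent and uniformly distributed in a unit ball $B$, then for every $t\in[0,1]$ the law of $\gamma_{yz}(t)$ is at most $Cm/m(B)$.
\item The heat semigroup $P_t=e^{t\Delta}$ preserves constants, and by \cite{JLZ} its kernel satisfies
\[
c\,e^{-\frac{d(y,z)^2}{3t}-Ct}\le m(B(y,\sqrt t))\,p_t(y,z)\le C\,e^{-\frac{d(y,z)^2}{5t}+Ct}.
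\]
\item For bounded $f$ we have $(1-e^{-2t})|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2$ \cite{AGS}.
\end{enumerate}

By \eqref{eq:ric}, the Ricci curvature is large wherever $\theta_\phi$ is large. The next lemma limits how much of a unit ball this can affect, however collapsed the ball is. The Liouville measure of minimizing geodesics was used in a related way by Smith \cite{Sm}.

\begin{lemma}\label{lem:key}
For every $\phi\in\mathcal H$ and $x\in X$ there is a Borel set $G\subset B(x,2)\cap\Omega$ with
\[
m(G)\ge c\,m(B(x,1)),\qquad\int_G\theta_\phi^n\le C .
\]
\end{lemma}

\begin{proof}
Put $B=B(x,1)$, $b=m(B)$ and $\theta=\theta_\phi$. Let $\gamma=\gamma_{yz}$ be the random geodesic of (R2). It has length less than $2$ and lies in $B(x,2)$. By (R2) and Lemma~\ref{lem:w}, the integral of $|\nabla\log(1+w)|$ over the part of $\gamma$ in $\Omega$ is almost surely finite. Since $w$ has compact sublevel sets, $\gamma$ almost surely stays in $\Omega$. It is then a smooth geodesic of $g_\eta$.

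Let $\Pi_t$ be the law of $\dot\gamma(t)$ in the tangent bundle of $\Omega$, and let $\mathcal L$ be the Liouville measure, the product of $m$ with Lebesgue measure on the fibres. By Bishop's comparison, the Jacobian of $\exp_y$ at $\dot\gamma(0)$ is at most $C$. The area formula therefore gives $\Pi_0\le Cb^{-2}\mathcal L$. The geodesic flow preserves $\mathcal L$, so
\begin{equation}\label{eq:liouville}
\Pi_t\le Cb^{-2}\mathcal L\qquad\text{for all }t\in[0,1].
\end{equation}
As $\gamma$ is minimizing, the second variation formula gives
\[
\int_0^1\sin^2(\pi t)\Ric(\dot\gamma,\dot\gamma)\,\dd t\le\frac{(2n-1)\pi^2}{2}.
\]
By \eqref{eq:ric}, it follows that $\int_{1/4}^{3/4}g_\theta(\dot\gamma,\dot\gamma)\,\dd t\le C$. Hence there are a time $t$ and a constant $C_1=C_1(n)$ such that $g_\theta(\dot\gamma(t),\dot\gamma(t))\le C_1$ with probability at least $\frac12$.

Put $D=\theta^n/\eta^n$. The ellipsoid $\{\xi:g_\theta(\xi,\xi)\le C_1\}$ in the tangent space at $y$ has $g_\eta$-volume $C/D(y)$. Let $G=\{y\in B(x,2)\cap\Omega:D(y)\le\Lambda/b\}$. By \eqref{eq:liouville} and (R1), the probability that $\dot\gamma(t)$ lies in such an ellipsoid and $\gamma(t)\notin G$ is at most
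\[
Cb^{-2}\,m(B(x,2))\,\frac b\Lambda\le\frac C\Lambda .
\]
Choose $\Lambda=\Lambda(n)$ so that this is at most $\frac14$. Then $\gamma(t)\in G$ with probability at least $\frac14$, and (R2) gives $m(G)\ge cb$. Finally $\int_GD\,\dd m\le\Lambda\, m(B(x,2))/b\le C$.
\end{proof}

\begin{prop}\label{prop:spread}
Let $\mu$ be an absolutely continuous probability measure on $M$, and let $q>0$. There is $\phi\in\mathcal H$ such that the balls of $\eta_\phi$ satisfy
\[
\mu(B(x,R))\le\frac{C(n,R)}{q^nV}\qquad\text{for all }x\in X,\ R>0 .
\]
\end{prop}

\begin{proof}
By (R1) it is enough to treat $R=1$. Put $\delta=1/(q^nV)$. After changing $\mu$ by at most $\delta$ in total variation, we may assume that $\mu=\zeta\nu$ with $0\le\zeta\in C_c^\infty(\Omega)$. Let $A=\max\zeta$. For $\phi\in\mathcal H$ we have $\mu=e^{-w}\zeta\,m$, and we set
\[
h=(1-\Delta)^{-1}(e^{-w}\zeta)=\int_0^\infty e^{-t}\int p_t(\cdot,z)\,\dd\mu(z)\,\dd t .
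\]
Then $hm$ is a probability measure. Let $\mathcal F(\phi)\in L^1(M,\dd V_\omega)$ be its density. We look for $\phi$ such that $hm$ is nearly proportional to $\theta_\phi^n$.

\emph{Step 1: $\mathcal F(\mathcal H)$ is relatively compact in $L^1$.} Equivalently, we show that the functions $he^w$ form a relatively compact subset of $L^1(\nu)$. Since $w\geq0$, we have
\[
0\le h\le A,\qquad\int|\nabla h|^2\dd m\le\int h\,\dd\mu\le A .
\]
The function $w_R=\min(w,R)$ lies in $W^{1,2}$ and satisfies $\Delta w_R\le2n$ weakly. Hence
\[
\int w_Rh\,\dd m=\int w_R\,\dd\mu-\int\langle\nabla w_R,\nabla h\rangle\,\dd m\le A\int e^w\dd\nu+2n=A\,m(\Omega)+2n .
\]
So $\int w\,he^w\dd\nu$ is bounded independently of $\phi$. Since $he^w\le Ae^R$ on $\{w\le R\}$, the family $\{he^w\}$ is uniformly integrable.

On each compact subset of $\Omega$, the measure $\dd V_\omega$ is bounded by a fixed multiple of $\nu$, and $\nu\le m$. The functions $h$ and $\log(1+w)$ have bounded $\eta$-energy and bounded $\nu$-integral. By \eqref{eq:trace} and the Cauchy--Schwarz inequality, they are bounded in $W^{1,1}_{\rm loc}(\Omega,\omega)$. By Rellich's theorem, every sequence of functions $he^w$ has an almost everywhere convergent subsequence. Vitali's theorem completes the step.

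\emph{Step 2: $\mathcal F$ is continuous for the $C^\infty$ topology.} If $\phi_j\to\phi$ in $\mathcal H$, the metrics converge locally smoothly on $\Omega$. Every subsequential limit of the functions $h_j$ is a bounded solution of finite energy of the equation for $h$. It equals $h$, because $C_c^\infty(\Omega)$ is dense in $W^{1,2}$. By Step 1, $\mathcal F(\phi_j)\to\mathcal F(\phi)$ in $L^1$.

\emph{Step 3: a fixed point.} The closed convex hull $\mathcal C$ of $\mathcal F(\mathcal H)$ is a compact set of probability densities. Let $Q$ be the heat operator of $(M,\omega)$ at a time so small that $\|Q\rho-\rho\|_{L^1}\le\delta$ for all $\rho\in\mathcal C$. Each $Q\rho$ is smooth and positive. By Yau's theorem \cite{Y78} there is a unique $\phi(\rho)\in\mathcal H$ of mean zero with
\[
\frac{\theta_{\phi(\rho)}^n}{n!}=q^nV\,(Q\rho)\,\dd V_\omega ,
\]
and $\rho\mapsto\phi(\rho)$ is continuous from $\mathcal C$ to $C^\infty(M)$. By Schauder's theorem, $\rho=\mathcal F(\phi(\rho))$ for some $\rho\in\mathcal C$. For $\phi=\phi(\rho)$ and every Borel set $G\subset\Omega$,
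\begin{equation}\label{eq:fixed}
\int_Gh\,\dd m\le\delta\int_G\frac{\theta_\phi^n}{n!}+\delta .
\end{equation}

\emph{Step 4.} Let $B=B(x,1)$. By (R1) and the lower bound in (R3) for $1\le t\le2$, we have $h\ge c\,\mu(B)/m(B)$ on $B(x,2)$. Insert the set $G$ of Lemma~\ref{lem:key} in \eqref{eq:fixed}. The left side is at least $c\,\mu(B)$, and the right side is at most $C\delta$.
\end{proof}

\section{Topological upper bounds for the Laplace spectrum}

Our test functions are square roots of heat kernel averages, in the spirit of the embeddings of Besson--Courtois--Gallot \cite{BCG}. They are nearly orthogonal to the first $k$ eigenfunctions once the density of those eigenfunctions has been spread out.

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:general}]
By Lemma~\ref{lem:kappa}, it suffices to prove
\begin{equation}\label{eq:goal}
\lambda_k\le\Big(\frac14+\eps\Big)\kappa+C(n,\eps)\Big(\frac kV\Big)^{\frac1n}.
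\end{equation}
Fix $0<\delta<\frac12$ and define $t$ by $e^{-2t}=\delta$. By (R3) and the Bishop--Gromov inequality, there is $R=R(n,\delta)$ such that on every $\RCD(-1,2n)$ space
\begin{equation}\label{eq:tail}
\int_{\{z:\,d(y,z)\ge R-1\}}p_t(y,z)\,\dd m(z)\le\delta^2\qquad\text{for all }y.
\end{equation}
Let $e_0,\dots,e_{k-1}$ be orthonormal eigenfunctions of $(M,\omega)$ for $\lambda_0,\dots,\lambda_{k-1}$, and let $\mu=\frac1k\sum_je_j^2\,\dd V_\omega$. Apply Proposition~\ref{prop:spread} with $q=C(n,\delta)(k/V)^{1/n}$, where the constant is so large that
\begin{equation}\label{eq:small}
k\,\mu(B(x,R))\le\delta^2\qquad\text{for all }x\in X.
\end{equation}
Choose a maximal $1$-separated set $\{x_i\}\subset X$ and a Borel partition of $X$ into sets $A_i$ with $B(x_i,\frac12)\subset A_i\subset B(x_i,1)$. The functions $h_i=P_t\mathbf 1_{A_i}$ are smooth and positive on $\Omega$, and their sum is $1$. Put $f_i=\sqrt{h_i}$.

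We first estimate the energies. Let $\xi$ be a tangent vector at $y\in\Omega$. For a finite sum $\sum c_i\mathbf 1_{A_i}$, property (R4) gives
\[
(1-\delta)\Big(\sum c_i\,\dd h_i(\xi)\Big)^2\le g_\eta(\xi,\xi)\sum c_i^2h_i(y).
\]
The choice $c_i=\dd h_i(\xi)/h_i(y)$ yields $4(1-\delta)\sum_i\dd f_i(\xi)^2\le g_\eta(\xi,\xi)$. Take the trace with respect to $g_\omega$ and use \eqref{eq:trace}:
\begin{equation}\label{eq:energy}
\sum_i\int_\Omega|\dd f_i|_\omega^2\,\dd V_\omega\le\frac{(\kappa+4nq)V}{4(1-\delta)} .
\end{equation}
The analytic set $M\setminus\Omega$ has real codimension at least two, so $f_i\in H^1(M,g_\omega)$.

Next let $\Pi$ be the orthogonal projection of $L^2(M,\dd V_\omega)$ onto the span of the $e_j$, and write $B_i=B(x_i,R)$. By the Cauchy--Schwarz inequality and \eqref{eq:small},
\[
\|\Pi(f_i\mathbf 1_{B_i})\|^2=\sum_j\Big(\int_{B_i}f_ie_j\,\dd V_\omega\Big)^2\le k\,\mu(B_i)\|f_i\|^2\le\delta^2\|f_i\|^2 .
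\]
By \eqref{eq:tail}, $\sum_if_i^2\mathbf 1_{X\setminus B_i}\le\delta^2$ at every point of $\Omega$. Since $\sum_i\|f_i\|^2=V$, the two estimates give $\sum_i\|\Pi f_i\|^2\le4\delta^2V$.

Every $f\in H^1(M,g_\omega)$ has energy at least $\lambda_k(\|f\|^2-\|\Pi f\|^2)$. Summing over the $f_i$ and using \eqref{eq:energy}, we find
\[
\lambda_k\le\frac{\kappa+4nq}{4(1-\delta)(1-4\delta^2)} .
\]
For $\delta$ small in terms of $\eps$, this is \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rem:sharp}\upshape
(a) Consider a tower of compact ball quotients of holomorphic sectional curvature $-4$, with injectivity radius tending to infinity. Here $-\bar S=4n(n+1)$, and the spectrum of the ball starts at $n^2$. The number of eigenvalues below any fixed $\lambda<n^2$ is $o(V)$ \cite{Do}. Taking $k=\lceil\delta V\rceil$ with $\delta$ small shows that the coefficient of $-\bar S$ in Theorem~\ref{thm:main} cannot be less than $\frac{n}{4(n+1)}$. So $\frac14$ is optimal among coefficients independent of $n$. We do not determine the best coefficient in a fixed dimension.

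(b) Let $\Sigma_j$ be closed hyperbolic surfaces with genus tending to infinity and $\lambda_1$ bounded away from zero \cite{BBD}. Their products with the unit sphere have $\bar S=0$, volume tending to infinity, and $\lambda_1$ bounded away from zero. So an additional term, such as the one in Theorem~\ref{thm:general}, is necessary for uniruled manifolds.
\end{remark}

\section{Topological upper bounds for the volume spectrum}\label{sec:width}

Let $\mathcal Z$ be the space of mod $2$ boundaries of codimension one in $M$, with the flat topology. It is weakly homotopy equivalent to $\mathbb{RP}^\infty$. A \emph{$k$-sweepout} is a continuous map from a finite complex to $\mathcal Z$, with no concentration of mass, that pulls back the generator of $H^k(\mathcal Z;\mathbb Z_2)$ to a nonzero class. The number $W_k$ is the infimum over all $k$-sweepouts of the supremum of the mass \cite{Gu,MN}.

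Below, $\Area$ denotes the $(2n-1)$-dimensional Hausdorff measure of $g_\omega$. As in \cite{GL,Li} we build sweepouts by repeated subdivision. The new point is that each scale has its own auxiliary metric, chosen to spread out the cost of the next finer subdivision.

\begin{lemma}\label{lem:cut}
Let $\eta=\eta_\phi$ and $T=\tr_{g_\omega}g_\eta$. Every open set $U\subset M$ contains a relatively closed set $\Sigma_U$ with
\[
\Area(\Sigma_U)\le C\int_U\sqrt T\,\dd V_\omega
\]
such that $U\setminus\Sigma_U$ is a finite disjoint union of open cells. One cell has arbitrarily small volume, and each of the others lies in an $\eta$-ball of radius $2$. The same holds, without the exceptional cell, for a smooth K\"ahler metric $\eta$ on $M$ with $\Ric(\eta)\geq-\eta$.
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $1$-separated set in $X$, and let $d_i=d(x_i,\cdot)$. On $\Omega$ we have $|\dd d_i|_\omega\le\sqrt T$. By the coarea formula there are radii $r_i\in(1,2)$ with
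\[
\Area(U\cap\Omega\cap\{d_i=r_i\})\le\int_{U\cap B(x_i,2)}\sqrt T\,\dd V_\omega .
\]
By (R1), the balls $B(x_i,2)$ have multiplicity at most $C$. Retain finitely many indices, so that the balls $B(x_i,r_i)$ cover all but a set of small volume. In the smooth case retain all of them. Let $\Sigma_U$ be the union of the corresponding level sets in $U\cap\Omega$ with $U\setminus\Omega$, which has area zero. Sort the points of $U\setminus\Sigma_U$ by the first index with $d_i<r_i$. The points with no such index form the exceptional cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $C_2=C(n,2)$ be the constant in Proposition~\ref{prop:spread}. For $j\geq0$ put
\[
q_j=\Big(\frac{C_2\,2^jk}{V}\Big)^{\frac1n},\qquad L_j=V\sqrt{\kappa+4nq_j}\ \le\ 2^{j/2}L_0 .
\]
By Lemma~\ref{lem:kappa}, it suffices to prove $W_k\le CL_0$.

Fix a Morse function $f:M\to(0,1)$. There is a constant $C_f$ such that each level set of $f$ has area at most $C_fr^{2n-1}$ in every $g_\omega$-ball of radius $r$. Choose $N$ so large that $\eta^{(N)}=q_N\omega$ has Ricci curvature at least $-1$, and that each level set of $f$ has area at most $L_0/k$ in every $\eta^{(N)}$-ball of radius $2$.

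We define metrics $\eta^{(j)}$, with traces $T_j$, for $j=N-1,\dots,0$ in this order. Given $\eta^{(j+1)}$, let $\eta^{(j)}$ be the metric of Proposition~\ref{prop:spread} for $q=q_j$ and the normalization of the measure $\sqrt{T_{j+1}}\,\dd V_\omega$. By \eqref{eq:trace} and the Cauchy--Schwarz inequality, $\int_M\sqrt{T_j}\,\dd V_\omega\le L_j$. This also holds for $j=N$. So for $j<N$, every $\eta^{(j)}$-ball $B$ of radius $2$ satisfies
\begin{equation}\label{eq:cell}
\int_B\sqrt{T_{j+1}}\,\dd V_\omega\le\frac{L_{j+1}}{2^jk}\le 2^{1-j/2}\,\frac{L_0}{k}.
\end{equation}

Now subdivide in the opposite order. Lemma~\ref{lem:cut} for $\eta^{(0)}$ cuts $M$ into cells of generation $0$, with $\Area(\Sigma_M)\le CL_0$. For $j<N$, cut each cell $U$ of generation $j$ into cells of generation $j+1$, using $\eta^{(j+1)}$. We take the exceptional cells so small that they too satisfy \eqref{eq:cell}. Then
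\begin{equation}\label{eq:wall}
\Area(\Sigma_U)\le C\,2^{-j/2}\,\frac{L_0}k\qquad\text{for every cell $U$ of generation }j<N .
\end{equation}
List the cells $U_1,U_2,\dots$ of generation $N$ so that the descendants of any cell are consecutive. Define $F=i+f$ on $U_i$. Then $F$ is defined almost everywhere, and its level sets have volume zero. For a cell $U$, let $I_U$ be the convex hull of $F(U)$. Within one generation these intervals are disjoint.

For a nonzero real polynomial $P$ of degree at most $k$, let $D_P=\{P\circ F<0\}$. If $I_U$ contains no root of $P$, then $D_P$ has no essential boundary in $U$. So the essential boundary of $D_P$ is contained in the union of the following sets: the set $\Sigma_M$; the sets $\Sigma_U$ for at most $k$ cells in each generation $j<N$; and at most $k$ level sets of $f$, each intersected with one cell of generation $N$. By \eqref{eq:wall}, the perimeter of $D_P$ is at most
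\[
CL_0+k\sum_{j\geq0}C\,2^{-j/2}\frac{L_0}k+k\cdot\frac{L_0}k\le CL_0 .
\]
The set $D_P$ depends continuously on $P$ in $L^1$, and $D_{-P}$ is its complement up to a null set. Hence $[P]\mapsto\partial D_P$ is a continuous map $\mathbb{RP}^k\to\mathcal Z$ which is nontrivial on fundamental groups, and therefore on $H^k(\,\cdot\,;\mathbb Z_2)$, as in \cite{Gu,MN}. Mass does not concentrate, since each cycle lies in the union of a fixed set of finite area and $k$ level sets of $f$. This map is a $k$-sweepout, and so $W_k\le CL_0$.
\end{proof}

\end{document}
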